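\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\Prob}{\mathbb P}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}
\newcommand{\bh}{\mathbf h}
\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bb}{\boldsymbol\beta}
\newcommand{\bg}{\boldsymbol\gamma}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
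\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\fE}{\mathfrak E}
\newcommand{\dr}{\,{\rm d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Additive systems of mixed degree]{Additive systems of mixed degree\\ and the square root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider highly non-singular systems of additive equations with arbitrary degrees and multiplicities. Let $K$ be the total degree and $\kappa$ the sum of the distinct degrees. We prove the Hasse principle, with a lower bound of the expected order for the number of solutions, in $2K+O(\sqrt{\kappa K\log K}+\kappa\log K)$ variables. For every set of degrees, the square root barrier is therefore attained asymptotically as the number of equations grows. Half as many variables suffice to represent almost all locally representable vectors, which is asymptotically best possible.
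\end{abstract}

\maketitle

\section{Introduction}

Given integers $c_{ij}$ and natural numbers $d_1,\dots,d_r$, we ask how many variables are needed to establish a local-global principle for the system
\begin{equation}\label{sys}
\Theta_i(\bx)=\sum_{j=1}^s c_{ij}x_j^{d_i}=0\qquad(1\le i\le r).
\end{equation}
Let $K=d_1+\dots+d_r$ be the total degree. One expects about $P^{s-K}$ solutions of size $P$. If every exponential sum showed square root cancellation on the minor arcs, the circle method would detect these solutions when $s>2K$. This threshold is the square root barrier.

The barrier has been reached for quadratic equations, beginning with Cook \cite{Cook}, for cubic equations by Br\"udern and Wooley \cite{BW}, and for certain mixtures of the two \cite{W15,BP,BrW}. The main conjecture in Vinogradov's mean value theorem \cite{BDG,W19} gives estimates of the same quality when all degrees up to the largest are present with non-increasing multiplicities. Some neighbouring systems are treated in \cite{BrW,W26}.

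For other sets of degrees much less is known. The method of Davenport and Lewis \cite{DL} factors the mean value into integrals that involve each degree only once. For $r$ equations of degree $k$ it leads to bounds of order $rk\log k$ (see \cite{BC,RY}). Brandes and Parsell \cite{BP} extended this factorization to repeated and differing degrees. For $r$ equations of degree $k$ together with $r$ of a smaller degree, their bound is about $4rk\log k$. Chow and Dietmann \cite{CD} have recently removed the logarithm in Waring's problem. However, a factorization argument inherits any loss in the underlying integrals once for each equation, and sharp estimates for those integrals are unknown even for a single cubic equation.

In this paper we show that the loss need not be repeated. For every set of degrees, the barrier is approached as the number of equations grows.

Let $\cD$ be the set of distinct degrees in \eqref{sys}, and let $\mu_d$ be the multiplicity of $d\in\cD$. Put
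\[
k=\max_{d\in\cD}d,\qquad M=\max_{d\in\cD}\mu_d,\qquad \kappa=\sum_{d\in\cD}d.
\]
We assume that $k\ge2$. Following \cite{BP}, we call the system \emph{highly non-singular} if, for each $d\in\cD$, any $\mu_d$ columns of the coefficient matrix of the forms of degree $d$ are linearly independent. Let $G^*(\bd)$ be the least number of variables from which onwards every highly non-singular system \eqref{sys} has a solution in positive integers, provided that it has a non-singular positive real solution and a non-singular $p$-adic solution for every prime $p$. Finally, write
\begin{equation}\label{Delta}
L=\log(16k^2K)\qquad\text{and}\qquad \Delta=3\sqrt{\kappa KL}+5\kappa L.
\end{equation}

\begin{theorem}\label{main}
One has $G^*(\bd)\le\lceil 2K+2\Delta\rceil$. More precisely, suppose that \eqref{sys} is highly non-singular with $s\ge2K+2\Delta$, and that it has non-singular solutions $\bxi_\infty\in(0,1)^s$ and $\bxi_p\in\Z_p^s$ for all $p$. Fix $\rho>0$ and $W_0\in\N$. Then for large $P$ there are $\gg P^{s-K}$ integer solutions $\bx\in[1,P]^s$ with
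\[
|\bx/P-\bxi_\infty|\le\rho\qquad\text{and}\qquad \bx-\bxi_p\in W_0\Z_p^s\quad(p\mid W_0).
\]
\end{theorem}

The ratio $K/\kappa$ is the mean of the multiplicities, weighted by degree. Since $L\ll\log K$, a little more than logarithmic growth of this mean is enough.

\begin{corollary}\label{cor}
Uniformly in the degrees, one has
\[
G^*(\bd)\le(2+o(1))K\qquad\text{as}\quad K/(\kappa\log\kappa)\to\infty.
\]
When the largest degree is fixed, one has $G^*(\bd)\le2K+O_k(\sqrt{K\log K})$, whatever the multiplicities.
\end{corollary}

For the system of $2r$ equations mentioned above, with degrees $k$ and $n$, this gives $(2+o(1))(k+n)r$ variables as soon as $r/\log k\to\infty$.

Half as many variables suffice to represent almost all vectors. Write $\Theta=(\Theta_1,\dots,\Theta_r)$. Let $\cL(P)$ be the set of $\bn\in\Z^r$ for which $\Theta(\bx)=\bn$ has a real solution in $[0,P]^s$ and a solution in $\Z_p^s$ for every $p$.

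\begin{theorem}\label{almostall}
Suppose that \eqref{sys} is highly non-singular with $s\ge K+\Delta$. Then $|\cL(P)|\asymp P^K$, and all but $o(P^K)$ of the vectors in $\cL(P)$ are of the form $\Theta(\bx)$ with $\bx\in[1,P]^s\cap\Z^s$.
\end{theorem}

Plainly this fails for $s<K$. Both theorems rest on the following mean value estimate, which gives the conjectured bound on a set of positive density.

\begin{theorem}\label{mvt}
Suppose that \eqref{sys} is highly non-singular with $s\ge K+\Delta-2$. Then there is a set $\cX\subseteq[1,P]^s\cap\Z^s$ with $|\cX|\gg P^s$ and
\[
\#\{(\bx,\by)\in\cX^2:\Theta(\bx)=\Theta(\by)\}\ll P^{2s-K}.
\]
\end{theorem}

The method has two limitations. Since it discards some tuples, it does not give an asymptotic formula for the number of solutions of \eqref{sys}. Also, when the multiplicities are bounded it gives only $G^*(\bd)\ll K\log K$.

The main new ingredient is Theorem~\ref{expansion}, proved in Section~2. It shows that adding a vector $(x^{k_1},\dots,x^{k_t})$, with $x$ smooth, expands an \emph{arbitrary} finite set at the optimal rate. The proof removes one prime factor of $x$ at a time, as in the work of Vaughan \cite{V89} and Wooley \cite{W97}. The difficulty lies in the case $t\ge2$, where the curve occupies only a thin set of residue classes. We overcome it by combining a $p$-adic incidence bound with Gallagher's larger sieve \cite{Gal}.

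In Section~3 we use this estimate to compare each variable with a random deletion of one equation of each degree. Comparing noise with random erasure in this way is an idea from information theory, due to Samorodnitsky \cite{Sam} and Polyanskiy and Wu \cite{PW}. The order in which the degrees disappear is that of \cite[Theorem~2.1]{BP}. The resulting bound loses a small power of $P$, which suffices for the minor arcs. We treat the major arcs in Section~4, prove Theorem~\ref{mvt} in Section~5, and deduce Theorems~\ref{main} and~\ref{almostall} in Section~6.

\section{The expansion estimate}

Throughout, the system \eqref{sys} is highly non-singular and $P$ is a large integer. Implied constants may depend on the system. An event holds \emph{with high probability} if its probability tends to $1$ as $P\to\infty$. Norms of functions on discrete sets refer to counting measure. We write $e(z)=e^{2\pi iz}$ and $\T=\R/\Z$.

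Put
\[
\tau=\frac1{8k^2},\quad \eta=\frac{\tau}{22s},\quad n=\lceil k/\eta\rceil,\quad Y=P^{(1-\eta)/n},\quad T=P^{\eta/n},
\]
and let $\cP$ be the set of primes in $(Y/T,Y]$. We may suppose that $T$ exceeds any fixed power of $\log P$. Choose $p_1,\dots,p_n\in\cP$ independently, each with probability proportional to $1/p$, and put $Q=p_1\cdots p_n$. Then choose an integer $z$ uniformly from $[1,P/Q]$, and set
\[
X=Qz.
\]
A similar set of integers is used in \cite{CD}. We have $P^\eta\le P/Q\le P^{2\eta}$, and so $\lfloor P/Q\rfloor\ge Y^k$. By Mertens' theorem $\sum_{p\in\cP}1/p\asymp1$, and an integer up to $P$ has $O(1)$ prime factors in $\cP$. Hence
\begin{equation}\label{flat}
\Prob(X=x)\asymp P^{-1}\quad\text{for every $x$ in the support of $X$.}
\end{equation}

In this section we fix exponents $1\le k_1<\dots<k_t\le k$, and write
\[
\bg(x)=(x^{k_1},\dots,x^{k_t}),\qquad \sigma=k_1+\dots+k_t.
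\]

\begin{theorem}\label{expansion}
Let $U\subset\Q^t$ be finite and non-empty. There is a set $\cG\subseteq U\times\N$ with the following properties.
\begin{enumerate}[(a)]
\item If $\bu$ is uniformly distributed on $U$ and independent of $X$, then $(\bu,X)\in\cG$ with probability $1-O(1/T)$.
\item No vector has more than $P^{10\eta}|U|^{1/\sigma}$ representations as $\bu+\bg(x)$ with $(\bu,x)\in\cG$.
\end{enumerate}
The estimates are uniform in $U$.
\end{theorem}

A box with sides $P^{k_1},\dots,P^{k_t}$ shows that the exponent $1/\sigma$ is sharp, apart from the factor $P^{10\eta}$. The form in which we use the theorem is the following.

\begin{corollary}\label{pointwise}
Let $\bu$ be a random element of $\Q^t$ that is independent of $X$ and takes at most $P^s$ values. Let $f$ and $g$ be the probability mass functions of $\bu$ and of $\bu+\bg(X)$. Then with high probability, uniformly in $f$, one has
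\[
g(\bu+\bg(X))\le P^{11\eta-1}f(\bu)^{1-1/\sigma}.
\]
\end{corollary}

\begin{proof}
Outside an event of probability $O(1/P)$, the point $\bu$ lies in one of the $O(\log P)$ sets $U_\lambda=\{\lambda<f\le2\lambda\}$, where $\lambda\ge P^{-s-1}$ is a power of $2$. We have $|U_\lambda|\le1/\lambda$. Let $\cG_\lambda$ be the set that the theorem attaches to $U_\lambda$. By (a), the pair $(\bu,X)$ lies in some $\cG_\lambda$ with high probability. By (b) and \eqref{flat},
\[
g_\lambda(\bv):=\Prob\big((\bu,X)\in\cG_\lambda,\ \bu+\bg(X)=\bv\big)\ll P^{10\eta-1}\lambda^{1-1/\sigma}.
\]
The sum of $g_\lambda(\bv)$ over those $\bv$ with $g(\bv)>T^{1/2}g_\lambda(\bv)$ is at most $T^{-1/2}$. The result follows on summing over $\lambda$.
\end{proof}

For a prime $p$, put $\Lambda_p=p^{k_1}\Z\times\dots\times p^{k_t}\Z$ and $G_p=\Z^t/\Lambda_p$. The next lemma says that $\bu+\bg(x)$ seldom lies in a small subset of $G_p$, except at points that confine $x$ to a few classes modulo $p$.

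\begin{lemma}\label{local}
Suppose that $t<k_t<p$ and $V\ge1$, and let $\cS\subseteq G_p$ satisfy $|\cS|\le V^\sigma$. There are sets $\cE(\bv)\subseteq\F_p$, for $\bv\in\cS$, such that
\begin{equation}\label{Esize}
\sum_{\bv\in\cS}|\cE(\bv)|\ll V|\cS|,
\end{equation}
and such that for every $\bu\in G_p$, with $x$ uniformly distributed modulo $p^{k_t}$,
\begin{equation}\label{poor}
\Prob\big(\bu+\bg(x)\in\cS,\ x\bmod p\notin\cE(\bu+\bg(x))\big)\ll Vp^{-1}(\log p)^{k_t+1}.
\end{equation}
\end{lemma}

\begin{proof}
If $V\ge p$ we take all the sets to be empty. We do the same if $V^\sigma\le p^t$. Indeed, the residue $x^{k_t}\bmod p^{k_t}$ determines a unit $x$ up to $k_t$ choices. Since $t\le k_t-1$, the probability in \eqref{poor} is then at most $p^{-1}+k_tp^{t-k_t}\ll p^{-1}$. We may therefore suppose that $V=p^\theta$ with $t/\sigma<\theta<1$.

Call a coset of $p^jG_p$ a ball of level $j$. For $1\le j\le k_t$ one has $p^{j-1}G_p/p^jG_p\cong\F_p^{t_j}$, where $t_j$ is the number of $i$ with $k_i\ge j$. Call $\cS$ \emph{regular} if there are integers $N_j$ such that each ball of level $j-1$ meeting $\cS$ contains between $N_j$ and $2N_j$ balls of level $j$ meeting $\cS$. By dyadic pigeonholing for $j=k_t,\dots,1$ in turn, every set has a regular subset of proportion $\gg(\log p)^{-k_t}$. Removing such subsets repeatedly, we partition $\cS$ into $O((\log p)^{k_t+1})$ regular sets. It therefore suffices to treat a regular set, and to prove \eqref{poor} for it without the logarithm.

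Put $\delta_j=N_jp^{-t_j}$. Since $\sum_jt_j=\sigma$, we have
\begin{equation}\label{deltas}
p^{-t}\le\delta_j\le1,\qquad \prod_j\delta_j\le|\cS|p^{-\sigma}\le p^{-(1-\theta)\sigma}.
\end{equation}
Let $\chi_j$ be the indicator function of the image of $\cS$ in $G_p/p^jG_p$. Let $\bar\chi_j$ be its average over balls of level $j-1$, so that $\bar\chi_j\le2\delta_j$. For $\bv\in G_p/p^jG_p$ and $a\in\F_p$, define
\begin{align*}
\psi_1(\bv,a)&=p^{-1}\sum_{y\in\F_p}\chi_1(\bv-\bg(a)+\bg(y)),\\
\psi_j(\bv,a)&=p^{-1}\sum_{y\in\F_p}\chi_j(\bv+p^{j-1}y\bg'(a))\qquad(j\ge2).
\end{align*}
We claim that
\begin{equation}\label{variance}
\sum_{\bv,a}\big(\psi_j(\bv,a)-\bar\chi_j(\bv)\big)^2\ll\sum_{\bv}\chi_j(\bv).
\end{equation}
To see this, apply Parseval's identity in each ball of level $j-1$. Consider a non-zero frequency $\bxi\in\F_p^{t_j}$. When $j=1$, the averaging multiplies its Fourier coefficient by $O(p^{-1/2})$, by Weil's bound. When $j\ge2$, the averaging annihilates the coefficient unless $\bxi\cdot\bg'(a)=0$, and this equation has fewer than $k_t$ roots. Summing over $a$ gives \eqref{variance} in both cases.

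Call $(\bv,a)$ \emph{rich at level $j$} if $\psi_j(\bv,a)>4\delta_j+1/V$. The pairs $(\bv,a)$ are partitioned into the sets
\[
\{(\bv-\bg(a)+\bg(y),y):y\in\F_p\}\quad\text{or}\quad\{(\bv+p^{j-1}y\bg'(a),a):y\in\F_p\},
\]
according as $j=1$ or $j\ge2$. On each of these sets, $\psi_j$ is constant and equal to the mean of $\chi_j$. For rich pairs we have $\psi_j\le2(\psi_j-\bar\chi_j)$. Hence \eqref{variance} gives
\[
\sum_{(\bv,a)\text{ rich}}\chi_j(\bv)=\sum_{(\bv,a)\text{ rich}}\psi_j(\bv,a)\le V\sum_{(\bv,a)\text{ rich}}\psi_j(\bv,a)^2\ll V\sum_{\bv}\chi_j(\bv).
\]
Let $\cE(\bv)$ be the set of $a$ for which $(\bv,a)$ is rich at some level. By regularity, the balls of level $j$ that meet $\cS$ contain the same number of its points, up to a bounded factor. This proves \eqref{Esize}.

Now fix $\bu$, and reveal the digits of $x$ in base $p$ one at a time, starting with the lowest. By Taylor's formula, the probability that $\chi_j(\bu+\bg(x))=1$, given $x$ modulo $p^{j-1}$, equals $\psi_j(\bu+\bg(x),x)$. In particular, the latter quantity depends only on $x$ modulo $p^{j-1}$. On the event in \eqref{poor}, for every $j$ this quantity is at most $4\delta_j+1/V$ and $\chi_j(\bu+\bg(x))=1$. By \eqref{deltas}, the probability of the event is thus at most
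\[
\prod_j(4\delta_j+p^{-\theta})\le\prod_j5\delta_j^{\theta/t}\ll p^{-(1-\theta)\theta\sigma/t}\le p^{\theta-1}.\qedhere
\]
\end{proof}

We now set up an induction on the number of prime factors. Let $0\le m\le n$, and suppose that for each $\bp\in\cP^m$ we are given an integer $Z(\bp)$ with $Y^k\le Z(\bp)\le P^{2\eta}$. For a finite non-empty set $U\subset\Z^t$, an \emph{edge} is a triple $(\bu,\bp,z)$ with $\bu\in U$, $\bp\in\cP^m$ and $1\le z\le Z(\bp)$. Its \emph{label} is $x=p_1\cdots p_mz$, and its \emph{target} is $\bu+\bg(x)$.

\begin{lemma}\label{descent}
Suppose that $t<k_t$, and put $B_m=P^{2\eta}T^{8m}$. One can declare certain edges to be good in such a way that
\begin{enumerate}[(a)]
\item for each $\bp$, a proportion at least $1-3m/T$ of the edges $(\bu,\bp,z)$ are good;
\item no vector is the target of more than $B_m|U|^{1/\sigma}$ good edges.
\end{enumerate}
\end{lemma}

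\begin{proof}
When $m=0$ we declare every edge good, noting that an edge is determined by its target and $z$. Suppose that $m\ge1$ and that the lemma holds for $m-1$.

For $p\in\cP$ and $\bv\in\Z^t$, put $U_{p,\bv}=U\cap(\bv+\Lambda_p)$. The vector $\bg(py)$ is the image of $\bg(y)$ under the diagonal isomorphism $\Z^t\to\Lambda_p$. After a translation and rescaling, the inductive hypothesis therefore applies to the edges with $p_1=p$ and $\bu\in U_{p,\bv}$. We call the good edges that it supplies \emph{provisionally good}.

Let $N$ run over the powers of $2$ in $[1,Y^\sigma]$, of which there are at most $T$, and write $V=N^{1/\sigma}$. Put
\[
\cS_{p,N}=\{\bv\in G_p:|U|/N\le|U_{p,\bv}|<2|U|/N\}.
\]
Then $|\cS_{p,N}|\le V^\sigma$, so Lemma~\ref{local} supplies sets $\cE_{p,N}(\bv)$. Their mean size is at most $TV$, and the probability in \eqref{poor} is at most $T^2V/Y$. Let $\cS^*_{p,N}$ be the set of $\bv\in\cS_{p,N}$ with $|\cE_{p,N}(\bv)|\le T^2V$.

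We declare an edge $(\bu,\bp,z)$, with label $x$ and target $\bv$, to be good if
\begin{enumerate}[(i)]
\item it is provisionally good;
\item the class of $\bu$ lies in none of the sets $\cS_{p_1,N}\setminus\cS^*_{p_1,N}$;
\item for each $N$, at most $T^5V$ primes $p\in\cP$ satisfy both $\bv\in\cS_{p,N}$ and $x\bmod p\notin\cE_{p,N}(\bv)$.
\end{enumerate}

Fix $\bp$. Condition (i) fails for a proportion at most $3(m-1)/T$ of the edges. The set $\cS^*_{p,N}$ omits a proportion at most $1/T$ of $\cS_{p,N}$, so (ii) fails for a proportion at most $2/T$. For (iii), fix also $\bu$ and $N$. If $p\nmid p_1\cdots p_m$, then as $z$ varies, $x$ takes each value modulo $p^{k_t}$ with probability at most $2p^{-k_t}$. The mean number of primes counted in (iii) is therefore at most $m+2T^2V\le T^3V$. By Markov's inequality, summed over $N$, condition (iii) fails for a proportion at most $1/T$. This proves (a).

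For (b), fix a target $\bv$ and put $\cR_N=\{p\in\cP:\bv\in\cS^*_{p,N}\}$. Suppose first that $|\cR_N|\le T^6V$ for every $N$. An edge with target $\bv$ and $p_1=p$ has $\bu\in U_{p,\bv}$. By (i), there are at most $B_{m-1}|U_{p,\bv}|^{1/\sigma}$ good edges of this kind. By (ii), there are none unless $p$ lies in some $\cR_N$ or $|U_{p,\bv}|<2|U|Y^{-\sigma}$. The total number is thus at most
\[
B_{m-1}(2|U|)^{1/\sigma}\Big(\frac{|\cP|}{Y}+\sum_N\frac{|\cR_N|}{V}\Big)\le2(1+T^7)B_{m-1}|U|^{1/\sigma}\le B_m|U|^{1/\sigma}.
\]

Suppose instead that $\cR=\cR_N$ has more than $T^6V$ elements for some $N$. Here we use the larger sieve. Let $J$ be the number of distinct labels of good edges with target $\bv$. By (iii), each label lies in $\cE_{p,N}(\bv)$ modulo $p$ for at least half of the primes $p\in\cR$. Each of these sets has at most $T^2V$ elements. The labels are at most $P^2$, so two distinct labels are congruent modulo at most $T$ primes. Cauchy's inequality gives
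\[
\big(\tfrac12J|\cR|\big)^2\le T^2V|\cR|\,\big(J|\cR|+TJ^2\big),
\]
whence $J\le8T^2V$. Since $\cS_{p,N}$ is non-empty for $p\in\cR$, we have $N<2|U|$. Each label belongs to at most $T^m$ edges with target $\bv$. There are consequently at most $16T^{m+2}|U|^{1/\sigma}\le B_m|U|^{1/\sigma}$ good edges with this target.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{expansion}$]
Different cosets of $\Z^t$ do not interact, so we may suppose that $U\subset\Z^t$. If $t<k_t$, apply Lemma~\ref{descent} with $m=n$ and $Z(\bp)=\lfloor P/(p_1\cdots p_n)\rfloor$. Take $\cG$ to be the set of pairs $(\bu,x)$ arising from good edges. Since $B_n=P^{10\eta}$, both assertions follow.

If $t=k_t$, the exponents are $1,\dots,t$. Write
\[
\widehat U(\bb)=\sum_{\bu\in U}e(\bb\cdot\bu),\qquad h(\bb)=\sum_{x\le P}e(\bb\cdot\bg(x)).
\]
The main conjecture in Vinogradov's mean value theorem \cite{BDG,W19} gives $\int_{\T^t}|h|^{2\sigma}\ll P^{\sigma+\eta}$. We also have $|\widehat U|\le|U|$ and $\int_{\T^t}|\widehat U|^2=|U|$. Hence H\"older's inequality gives
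\[
\int_{\T^t}|\widehat Uh|^2\dr\bb\le\Big(\int_{\T^t}|\widehat U|^2\Big)^{1-1/\sigma}\Big(\int_{\T^t}|\widehat U|^2|h|^{2\sigma}\Big)^{1/\sigma}\ll P^{1+\eta}|U|^{1+1/\sigma}.
\]
On average over $\bu\in U$ and $x\le P$, the vector $\bu+\bg(x)$ therefore has $O(P^\eta|U|^{1/\sigma})$ representations. Markov's inequality and \eqref{flat} complete the proof.
\end{proof}

\section{The minor arcs}

Let $\bc_{d,j}\in\Z^r$ be the coefficient of $x_j^d$ in $\Theta(\bx)$. Let $X_1,\dots,X_s$ be independent copies of $X$, and for $A\subseteq\{1,\dots,s\}$ put
\[
S_A=\sum_{j\in A}\sum_{d\in\cD}X_j^d\,\bc_{d,j}.
\]
For $B\subseteq\{1,\dots,s\}$, let $\pi_B$ be the quotient map of $\Q^r$ by the span of the $\bc_{d,j}$ with $d\in\cD$ and $j\in B$. By the non-singularity condition, if $|B|=m$ then $\max(\mu_d-m,0)$ equations of degree $d$ survive in this quotient. Accordingly we write
\[
\cD_m=\{d\in\cD:\mu_d>m\},\qquad\kappa_m=\sum_{d\in\cD_m}d,\qquad K_m=\sum_{l\ge m}\kappa_l.
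\]
Thus $K_m$ is the total degree of the quotient system. We have $K_0=K$, and $K_m=0$ for $m\ge M$.

Let $\varpi(A,B)$ be the random variable obtained by evaluating the probability mass function of $\pi_BS_A$ at the point $\pi_BS_A$. If $\pi_BS_A$ were equidistributed, this would have order $P^{-K_m}$. The next lemma comes within a factor $P^\tau$ of that bound, which is enough to dispose of the minor arcs in Section~5. Put
\[
R=2\sqrt{\kappa KL}+4\kappa L.
\]

\begin{lemma}\label{erasure}
Let $A$ and $B$ be disjoint, with $|B|=m$ and $|A|\ge K_m+R$. Then with high probability $\varpi(A,B)\le P^{\tau-K_m}$.
\end{lemma}

\begin{proof}
Suppose that $m<M$, and write $A=A'\cup\{j\}$ with $j\notin A'$. Put $B'=B\cup\{j\}$. The vectors $\pi_B\bc_{d,j}$ with $d\in\cD_m$ form a basis of the kernel of the map $\pi_B\Q^r\to\pi_{B'}\Q^r$. Condition on the value of $\pi_{B'}S_{A'}$, which equals $\pi_{B'}S_A$, and use this basis to identify the corresponding fibre with $\Q^{|\cD_m|}$. Then $\pi_BS_{A'}$ becomes a random point $\bu$ independent of $X_j$. Moreover $\pi_BS_A$ becomes $\bu+\bg(X_j)$, where the set of exponents is $\cD_m$. In the notation of Corollary~\ref{pointwise},
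\[
f(\bu)=\frac{\varpi(A',B)}{\varpi(A',B')},\qquad g(\bu+\bg(X_j))=\frac{\varpi(A,B)}{\varpi(A',B')}.
\]
Define $\delta(A,B)$ by $\varpi(A,B)=P^{\delta(A,B)-K_m}$. Since $K_m-K_{m+1}=\kappa_m$, the corollary shows that with high probability
\begin{equation}\label{recursion}
\delta(A,B)\le\Big(1-\frac1{\kappa_m}\Big)\delta(A',B)+\frac1{\kappa_m}\delta(A',B')+11\eta.
\end{equation}
In other words, a new variable is at least as useful as deleting one equation of each surviving degree with probability $1/\kappa_m$.

Put $y=\min\{1/(2\kappa),\sqrt{L/(\kappa K)}\}$ and
\[
D(a,m)=K(1-y)^a\prod_{l\ge m}(1-y\kappa_l)^{-1}.
\]
For $m<M$ we have
\[
\Big(1-\frac1{\kappa_m}\Big)D(a,m)+\frac1{\kappa_m}D(a,m+1)=(1-y)D(a,m)=D(a+1,m).
\]
Also $\delta(\emptyset,B)=K_m\le D(0,m)$, and $\delta(A,B)=0$ when $m\ge M$. By \eqref{recursion} and induction on $|A|$, for all disjoint $A$ and $B$ one has with high probability
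\[
\delta(A,B)\le D(|A|,|B|)+11\eta|A|.
\]
The last term is at most $\tau/2$. Since $y\kappa_l\le1/2$, we have $-\log(1-y\kappa_l)\le y\kappa_l+y^2\kappa_l^2$. Furthermore $\sum_l\kappa_l^2\le\kappa K$. For $a\ge K_m+R$ it follows that
\[
D(a,m)\le K\exp(-yR+y^2\kappa K)\le Ke^{-L}=\tau/2,
\]
because $yR\ge2L$ and $y^2\kappa K\le L$.
\end{proof}

\section{The major arcs}

For $\varphi(x)=\beta_1x+\dots+\beta_kx^k$, write $I(\bb)=\int_0^1e(\varphi(x))\dr x$. When $\bb$ is rational, let $S(\bb)$ be the mean of $e(\varphi(x))$ over a period in $\Z$.

Suppose that $Z$ is large and that $|\sum_{x\le Z}e(\varphi(x))|\ge Z^{1-\tau}$. By \cite[Theorem~1.6]{W12}, there are integers $q,a_1,\dots,a_k$ without common factor such that
\[
1\le q\le Z^{1/(4k)},\qquad|q\beta_j-a_j|\le Z^{1/(4k)-j}\quad(1\le j\le k).
\]
In particular $a_j=0$ whenever $\beta_j=0$. Put $\theta_j=Z^j(\beta_j-a_j/q)$. By \cite[Theorem~7.2]{V}, the sum equals $ZS(\mathbf a/q)I(\boldsymbol\theta)+O(Z^{1/(4k)})$, and so
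\begin{equation}\label{weyl}
\Big|Z^{-1}\sum_{x\le Z}e(\varphi(x))\Big|\le2|S(\mathbf a/q)I(\boldsymbol\theta)|\ll q^{-1/(2k)}(1+|\boldsymbol\theta|)^{-1/k}.
\end{equation}
The second inequality follows from \cite[Theorems~7.1 and~7.3]{V}.

We return to the exponents $k_1<\dots<k_t$ of Section~2, and regard $I$ and $S$ as functions of the corresponding $t$ coefficients. Put
\[
F(\bb)=P^{-1}\sum_{x\le P}e(\bb\cdot\bg(x)),\qquad\mathfrak M=\{\bb\in\T^t:|F(\bb)|\ge P^{-\tau}\}.
\]

\begin{lemma}\label{major}
For each real $w>\sigma$ one has $\int_{\mathfrak M}|F(\bb)|^{2w}\dr\bb\ll_wP^{-\sigma}$.
\end{lemma}

\begin{proof}
By \eqref{weyl}, the integral is $O(P^{-\sigma}\mathfrak J\mathfrak S)$, where
\[
\mathfrak J=\int_{\R^t}|I(\bb)|^{2w}\dr\bb,\qquad\mathfrak S=\sum_{\bb\in(\Q/\Z)^t}|S(\bb)|^{2w}.
\]
We show that both are finite, following the ideas of \cite[Chapters~1 and~2]{ACK}. Write $\varphi(x)=\bb\cdot\bg(x)$.

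Divide $[0,1]$ into $O(1)$ intervals, on each of which $\varphi'$ is monotonic and a single $j\ge1$ maximizes $|\varphi^{(j)}|^{1/j}$. Van der Corput's lemma then shows that if $|I(\bb)|\ge\lambda$, there is an $x\in[0,1]$ with $\varphi^{(j)}(x)\ll\lambda^{-j}$ for all $j\ge1$. By Taylor's formula we may take $x$ to be a multiple of $\lambda$. For fixed $x$, the conditions with $j=k_t,\dots,k_1$ are triangular in $\bb$, and define a set of measure $O(\lambda^{-\sigma})$. Thus $|I|\ge\lambda$ on a set of measure $O(\lambda^{-\sigma-1})$. As $2w>\sigma+1$, the integral $\mathfrak J$ is finite.

The convergence of $\mathfrak S$ is trivial when $\sigma=1$, and follows from the bound for quadratic Gauss sums when $\sigma=2$. Suppose that $\sigma\ge3$, so that $t\le\sigma-1$. We have $\mathfrak S=\prod_p\mathfrak S_p$, where $\mathfrak S_p$ is the sum over those $\bb$ whose order is a power of $p$. For such $\bb$, the quantity $S(\bb)$ is the mean of $e(\varphi)$ over $\Z_p$.

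Consider any polynomial over $\Q_p$ of degree at most $k$ whose non-constant coefficients have least common denominator $p^h$. The corresponding mean is
\begin{equation}\label{weil}
O(p^{-1/2})\quad\text{if }h=1,\qquad O(p^{-1})\quad\text{if }h\ge2.
\end{equation}
This is trivial for $p\le k$. For $p>k$ the first bound is Weil's, and the second follows on substituting $x=y+p^{h-1}z$ and summing over $z$.

For $\bb\ne\mathbf 0$, let $l\ge1$ be least such that $\varphi(x_0+p^ly)-\varphi(x_0)\in\Z_p[y]$ for some $x_0\in\Z_p$. There are $p^l$ choices for $x_0$ modulo $p^l$. For each of them, the coefficients of $y^{k_t},\dots,y^{k_1}$ leave at most $p^{l\sigma}$ choices for $\bb$. We claim that $S(\bb)\ll p^{1/2-l}$.

All but $O(1)$ of the classes $x_0+p^{l-1}\Z_p$ have distance greater than $p^{1-l}/|k!|_p$ from every root of $\varphi'$ in $\overline{\Q}_p$. On such a class, factorizing $\varphi'$ and integrating gives
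\[
\varphi(x_0+p^{l-1}y)=\varphi(x_0)+p^{l-1}\varphi'(x_0)(y+p\psi(y))
\]
with $\psi\in\Z_p[y]$. The map $y\mapsto y+p\psi(y)$ preserves Haar measure on $\Z_p$, and $p^{l-1}\varphi'(x_0)\notin\Z_p$ by the minimality of $l$. These classes therefore contribute nothing. By \eqref{weil} and the minimality of $l$, each remaining class contributes $O(p^{1/2-l})$. This proves the claim.

Using \eqref{weil} for $l=1$ and the claim for $l\ge2$, we obtain
\[
\mathfrak S_p-1\ll p^{t-w}+p^{\sigma+1-2w}+\sum_{l\ge2}p^{l(\sigma+1)-w(2l-1)}\ll p^{-1-(w-\sigma)}.
\]
Hence $\mathfrak S$ converges.
\end{proof}

\section{The mean value estimate}

We now remove the factor $P^\tau$ from Lemma~\ref{erasure}. Only a small block of variables can be spared for this purpose at any one time. The block is used to eliminate a corresponding number of equations, so that almost all the surplus of variables is available again at the next step.

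\begin{lemma}\label{L2}
Let $A$ and $B$ be disjoint, with $|B|=m$ and
\begin{equation}\label{surplus}
|A|\ge K_m+K_m/\sqrt K+|\cD_m|+R+\sqrt K+\kappa+1.
\end{equation}
Then there is an event $\fE(A,B)$ of high probability, depending only on the $X_j$ with $j\in A$, such that
\[
\sum_{\bv}\Prob\big(\fE(A,B),\ \pi_BS_A=\bv\big)^2\ll P^{-K_m}.
\]
\end{lemma}

\begin{proof}
We use downward induction on $m$, the case $m\ge M$ being trivial. For $m<M$ put
\[
\ell=\min\Big\{\big\lceil\sqrt K/\kappa_m\big\rceil,\ \min_{d\in\cD_m}(\mu_d-m)\Big\},
\]
so that $K_{m+\ell}=K_m-\ell\kappa_m$. Choose $C\subseteq A$ with $|C|=\ell\kappa_m+1$, and put $A'=A\setminus C$. Since $|C|\le\sqrt K+\kappa+1$, Lemma~\ref{erasure} applies to $(A',B)$. Moreover, either $\ell\kappa_m\ge\sqrt K$ or $|\cD_{m+\ell}|<|\cD_m|$. Hence $(A',B\cup J)$ satisfies \eqref{surplus} for every $J\subseteq C$ with $|J|=\ell$.

Let $\fE(A,B)$ be the intersection of all the events $\fE(A',B\cup J)$ with the event $\varpi(A',B)\le P^{\tau-K_m}$. It has high probability, and it is independent of the $X_j$ with $j\in C$. On the lattice $\Gamma=\pi_B\Z^r$ define
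\[
f(\bv)=\Prob\big(\fE(A,B),\ \pi_BS_{A'}=\bv\big),
\]
and let $f_J$ be the push-forward of $f$ to $\pi_{B\cup J}\Z^r$. By construction,
\begin{equation}\label{fbounds}
\|f\|_2^2\le P^{\tau-K_m},\qquad\|f_J\|_2^2\ll P^{-K_{m+\ell}}.
\end{equation}

Take the exponents in Section~4 to be the elements of $\cD_m$, so that $\sigma=\kappa_m$. For $\alpha\in\widehat\Gamma={\rm Hom}(\Gamma,\T)$ and $j\in C$, put
\[
\bb_j=\big(\alpha(\pi_B\bc_{d,j})\big)_{d\in\cD_m}\in\T^t.
\]
By \eqref{flat} and positivity, we may replace the $X_j$ with $j\in C$ by uniform variables on $[1,P]$, at the cost of a constant factor. By Parseval's identity, the sum in the lemma is therefore
\[
\ll\int_{\widehat\Gamma}|\widehat f(\alpha)|^2\prod_{j\in C}|F(\bb_j)|^2\dr\alpha.
\]
The set on which some $\bb_j$ lies outside $\mathfrak M$ contributes at most $P^{-2\tau}\|f\|_2^2$, which is acceptable by \eqref{fbounds}.

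On the remaining set, let $J$ consist of the $\ell$ indices for which $|F(\bb_j)|$ is largest. With $w=|C|/\ell>\kappa_m$ we then have
\[
\prod_{j\in C}|F(\bb_j)|^2\le\prod_{j\in J}\mathbf 1_{\mathfrak M}(\bb_j)|F(\bb_j)|^{2w}.
\]
There are $O(1)$ possibilities for $J$, and we fix one. The vectors $\pi_B\bc_{d,j}$ with $d\in\cD_m$ and $j\in J$ are linearly independent, because $m+\ell\le\mu_d$. Thus $\alpha\mapsto(\bb_j)_{j\in J}$ is a surjective homomorphism onto $\T^{t\ell}$. By orthogonality, the mean of $|\widehat f|^2$ over any fibre of this map is at most $\sum f(\bv)f(\bv')$, where the sum is over pairs with $\bv-\bv'$ in the span of these vectors. This sum is $\|f_J\|_2^2$. By Lemma~\ref{major} and \eqref{fbounds}, the contribution from $J$ is at most
\[
\|f_J\|_2^2\Big(\int_{\mathfrak M}|F(\bb)|^{2w}\dr\bb\Big)^\ell\ll P^{-K_{m+\ell}-\ell\kappa_m}=P^{-K_m}.\qedhere
\]
\end{proof}

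Since $L\ge4$ and $\kappa\ge2$, we have $\Delta-R\ge2\sqrt K+2\kappa+3$. Hence \eqref{surplus} holds with $B=\emptyset$ whenever $|A|\ge K+\Delta-2$. Theorem~\ref{mvt} now follows from \eqref{flat}, on taking $A=\{1,\dots,s\}$ and letting $\cX$ be the set of values of $(X_1,\dots,X_s)$ for which $\fE(A,\emptyset)$ occurs.

\section{Proof of Theorems~\ref{main} and~\ref{almostall}}

Write $\widehat\Z=\prod_p\Z_p$. For each $j$ fix a set
\[
\Omega_j=\mathcal I_j\times(b_j+W_0\widehat\Z),
\]
where $\mathcal I_j\subseteq[0,1]$ is a closed interval of positive length and $b_j\in\Z$. Implied constants may now depend on these sets. The pair $(X/P,X)$ becomes equidistributed in $[0,1]\times\widehat\Z$, since $z$ is uniform on a long interval and $Q$ has no small prime factors.

From now on we condition each $X_j$ on the event $(X_j/P,X_j)\in\Omega_j$. This multiplies probabilities by $O(1)$. Let $f_A$ be the resulting probability mass function of $S_A$. It is supported in a box containing $O(P^K)$ points. When $|A|\ge K+\Delta-2$, Lemma~\ref{L2} gives a decomposition
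\begin{equation}\label{split}
f_A=f_A'+f_A'',\qquad f_A',f_A''\ge0,\qquad\|f_A'\|_2^2\ll P^{-K},\qquad\|f_A''\|_1=o(1).
\end{equation}

We first need a qualitative estimate of Weyl type. For $\bb\in\T^{\cD}$, let $h_j(\bb)$ be the expectation of $e(\sum_{d\in\cD}\beta_dX_j^d)$.

\begin{lemma}\label{inverse}
Fix $\lambda>0$. If $P$ is large and $|h_j(\bb)|\ge\lambda$, there is a natural number $q\ll_\lambda1$ with $\|q\beta_d\|\ll_\lambda P^{-d}$ for all $d\in\cD$.
\end{lemma}

\begin{proof}
We allow constants to depend on $\lambda$. For a set of $Q$ of probability $\gg1$, the sum of $e(\sum_d\beta_dQ^dz^d)$ over the admissible $z$ has modulus $\gg P/Q$. Detect the congruence on $z$ by additive characters, and write the interval for $z$ as the difference of two initial intervals. Then \eqref{weyl} supplies $q\ll1$ with
\begin{equation}\label{goodQ}
\|q\beta_dQ^d\|\ll(Q/P)^d\le P^{-\eta}\qquad(d\in\cD).
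\end{equation}
Each value of $Q$ has probability $O(1/Q)$. Hence, for some fixed $q$ and some $H$, the bound \eqref{goodQ} holds for $\gg H/\log P$ values of $Q$ in $(H,2H]$.

We now use \cite[Lemma~4.5]{GT}. It implies that if $\|\theta x^d\|\le\varepsilon$ for at least $\delta N$ natural numbers $x\le N$, where $4\varepsilon\le\delta<1/2$, then $\|q'\theta\|\ll\varepsilon\delta^{-O(1)}N^{-d}$ for some natural number $q'\ll\delta^{-O(1)}$. Thus for each $d$ we may write $\beta_d=a/q'+\zeta$ with $(a,q')=1$ and
\[
q'+P^d|\zeta|\ll(\log P)^{O(1)}.
\]
Take one $Q$ satisfying \eqref{goodQ}. We have $qQ^d\zeta\ll P^{-\eta/2}$, so \eqref{goodQ} forces $q'\mid qQ^d$. As $Q$ has no small prime factors, we get $q'\mid q$. Then \eqref{goodQ} gives $\zeta\ll P^{-d}$.
\end{proof}

Give $\mathbb G=\R^r\times\widehat\Z^r$ its usual Haar measure, and define $\iota:\Z^r\to\mathbb G$ by
\[
\iota(\bn)=\big((n_iP^{-d_i})_{i\le r},\bn\big).
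\]
The distribution of $\iota(S_A)$ converges weakly to a measure $\nu_A$. This is the image of the uniform measure on $\prod_{j\in A}\Omega_j$ under the part of $\Theta$ that involves the variables in $A$. It is a product of local measures, one for each place $v$ of $\Q$.

Suppose that $|A|\ge K+\Delta-2$. By \eqref{split} and Cauchy's inequality, we have $\int\phi\dr\nu_A\ll\|\phi\|_{L^2}$ for every continuous $\phi$ of compact support. Hence $\nu_A$ has a compactly supported density $\Phi_A\in L^2(\mathbb G)$. The local measures then have densities $\Phi_{A,v}\in L^2$. By the martingale convergence theorem, $\Phi_A=\prod_v\Phi_{A,v}$, both in $L^2$ and almost everywhere. The product of the local $L^2$-norms is finite, and so
\begin{equation}\label{euler}
\sum_p\|\Phi_{A,p}-1\|_{L^2}^2<\infty.
\end{equation}

Given $W\in\N$ and $\delta>0$, partition $\mathbb G$ into \emph{cells}, each the product of a half-open cube of side $\delta$ and a residue class modulo $W$. We say that the partition is sufficiently fine if $\delta$ is small enough and $W$ is divisible by a suitable integer. Let $\overline\Phi_A$ be the function obtained by averaging $\Phi_A$ over each cell.

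\begin{lemma}\label{llt}
Suppose that $|A|\ge K+\Delta-1$, and let $\varepsilon>0$. For every sufficiently fine partition, and all $P$ that are large in terms of it, one has
\[
\sum_{\bn\in\Z^r}\big|f_A(\bn)-P^{-K}\overline\Phi_A(\iota(\bn))\big|\le\varepsilon.
\]
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the set of $\bh\in W\Z^r$ with $|h_i|\le\delta P^{d_i}$ for all $i$. By the non-singularity condition there is a fixed $D\in\N$ such that, when $D\mid W$, every $\bh\in\mathcal H$ can be written as
\[
\bh=\sum_{j\in A}\bh_j,\qquad\bh_j=\sum_{d\in\cD}m_{d,j}\bc_{d,j},
\]
with integers $m_{d,j}\ll\delta P^d$ divisible by $W/D$.

Fix $j\in A$ and apply \eqref{split} to $A\setminus\{j\}$. By Cauchy's inequality and Parseval's identity,
\[
\|f_A(\cdot+\bh_j)-f_A\|_1\ll o(1)+\sup_{\bb}\Big|h_j(\bb)\Big(1-e\Big(\sum_d\beta_dm_{d,j}\Big)\Big)\Big|.
\]
Let $\lambda>0$. Where $|h_j(\bb)|<\lambda$, the last expression is at most $2\lambda$. Elsewhere Lemma~\ref{inverse} shows that it is $O_\lambda(\delta)$, provided that $W$ is sufficiently divisible. For a sufficiently fine partition and large $P$, we therefore have $\|f_A(\cdot+\bh)-f_A\|_1\ll\lambda$ for all $\bh\in\mathcal H$.

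Each cell contains $(1+o(1))(\delta/W)^rP^K\gg|\mathcal H|$ points $\iota(\bn)$, and the differences of the corresponding $\bn$ lie in $\mathcal H$. Hence $f_A$ differs from its average over cells by $O(\lambda)$ in $\ell^1$. The implied constant is independent of the partition. Finally, $\nu_A$ is absolutely continuous, so the $f_A$-mass of each cell tends to its $\nu_A$-measure. Only finitely many cells are involved, and the lemma follows on taking $\lambda$ small.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main}$]
Choose the sets $\Omega_j$ so as to impose the conditions of the theorem, with $\bxi_\infty$ in the interior of $\prod_j\mathcal I_j$. Partition the indices into sets $A$ and $B$, each of size at least $K+\Delta-1$. Change the signs of the coefficients of the variables in $B$. This preserves the non-singularity condition, and the system becomes $S_A=S_B$.

We have
\[
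\int_{\mathbb G}\Phi_A\Phi_B=\prod_v\chi_v,\qquad\text{where}\quad\chi_v=\int\Phi_{A,v}\Phi_{B,v}.
\]
Since $\chi_p-1=\int(\Phi_{A,p}-1)(\Phi_{B,p}-1)$, the product converges absolutely by \eqref{euler}. The function
\[
\bu\mapsto\int\Phi_{A,v}(\bu+\by)\Phi_{B,v}(\by)\dr\by
\]
is continuous, being a convolution of two functions in $L^2$. It is the density at $v$ of the values of the original system $\Theta$. The implicit function theorem, applied at $\bxi_v$, bounds this density below by a positive constant near $\mathbf 0$. Thus every $\chi_v$ is positive, and consequently
\[
c=\int_{\mathbb G}\min(\Phi_A,\Phi_B)>0.
\]

Averaging both densities over cells does not decrease this integral. Lemma~\ref{llt}, with $\varepsilon=c/5$, therefore gives $\sum_{\bn}\min(f_A(\bn),f_B(\bn))\ge c/2$ for large $P$. The sum has $O(P^K)$ non-zero terms, so Cauchy's inequality yields
\[
\Prob(S_A=S_B)=\sum_{\bn}f_A(\bn)f_B(\bn)\gg P^{-K}.
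\]
Each value of $(X_1,\dots,X_s)$ has probability $O(P^{-s})$. There are thus $\gg P^{s-K}$ solutions of the required kind.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{almostall}$]
The upper bound for $|\cL(P)|$ is trivial. The lower bound follows from Theorem~\ref{mvt} and Cauchy's inequality.

Take $A=\{1,\dots,s\}$ and $\Omega_j=[0,1]\times\widehat\Z$, and drop the suffix $A$. Put $\Sigma_\infty=\Theta([0,1]^s)$, $\Sigma_p=\Theta(\Z_p^s)$ and $\Sigma=\prod_v\Sigma_v$. Then $\Sigma$ is compact, and $\cL(P)=\iota^{-1}(\Sigma)$.

We claim that $\Phi>0$ almost everywhere on $\Sigma$. The critical values of $\Theta$ lie in a proper subvariety. Also, the semialgebraic set $\Theta((0,1)^s)$ differs from its closure $\Sigma_\infty$ by a null set. Hence the implicit function theorem gives $\Phi_v>0$ almost everywhere on $\Sigma_v$. The functions $\Phi_p-1$ are independent and have mean zero. By \eqref{euler}, both $\sum_p(\Phi_p-1)$ and $\sum_p(\Phi_p-1)^2$ converge almost everywhere. Apart from a null set, the product $\prod_v\Phi_v$ therefore vanishes only where a factor does. This proves the claim.

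Let $\varepsilon>0$. Choose $\lambda>0$ so that the part of $\Sigma$ on which $\Phi\le2\lambda$ has measure less than $\varepsilon$. As the partition becomes finer, $\overline\Phi$ tends to $\Phi$ in $L^1$, and the measure of the union of the cells meeting $\Sigma$ tends to that of $\Sigma$. For a sufficiently fine partition, the cells that meet $\Sigma$ and have $\overline\Phi<\lambda$ thus have total measure less than $2\varepsilon$. For large $P$ they account for at most $3\varepsilon P^K$ elements of $\cL(P)$.

Every other unrepresented $\bn\in\cL(P)$ has $f(\bn)=0$ and $\overline\Phi(\iota(\bn))\ge\lambda$. By Lemma~\ref{llt}, applied with $\varepsilon\lambda$ in place of $\varepsilon$, there are at most $\varepsilon P^K$ of these. Since $\varepsilon$ is arbitrary, the proof is complete.
\end{proof}

\end{document}
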